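\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\End{\mathrm{End}}
\def\ord{\mathrm{ord}}
\def\Spec{\mathrm{Spec}}
\def\cR{\check{R}}
\def\qed{$\hfill \blacksquare$}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\numberwithin{lem}{section}
\numberwithin{theo}{section}
\numberwithin{prop}{section}
\numberwithin{cor}{section}

\begin{document}
\title{Classification of elliptic quantum R-matrices with $\Z_n\times\Z_n$ symmetry and the uniqueness of Belavin's solution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 1981, Belavin \cite{Be} proposed a way to extend Baxter's eight-vertex R-matrix \cite{Ba} from $\C^2$ to $\C^n$. One takes two matrices $g_1,g_2$ which commute up to a primitive $n$-th root of unity. One then looks for solutions $R(u)$ of the quantum Yang-Baxter equation which commute with $g_j\otimes g_j$ and are doubly periodic up to conjugation by $g_j\otimes 1$. Belavin wrote down such a function with one pole per period. Proofs that it solves the equation were given in \cite{CC}, \cite{Ch}, \cite{Bo}, \cite{T}.

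For the classical equation the corresponding uniqueness problem was settled almost at once. Belavin and Drinfeld \cite{BD} proved that the classical limits of these R-matrices are the only nondegenerate elliptic r-matrices for simple Lie algebras. Etingof and Schiffmann \cite{ES}, building on \cite{S}, placed them in a larger family. They attached an elliptic \textit{dynamical} r-matrix to each automorphism of an affine Dynkin diagram, and solved the associated KZB equations by twisted traces. The dynamical variables disappear only when the automorphism is a transitive rotation of an $n$-gon, and one then recovers Belavin's r-matrix. Quantum dynamical R-matrices interpolating between those of Felder and Belavin can be found in \cite{LOSZ}.

Uniqueness at the quantum level is a different problem. A quantum R-matrix is not given as a deformation of the identity. It could have any number of poles, or exist only at a root of unity, or only on one particular elliptic curve. The theorem of \cite{BD} says nothing about such solutions. For $n=2$ the equations were solved by Baxter \cite{Ba}, and more general $4\times 4$ solutions were studied by Krichever \cite{Kr}. For larger $n$ the closest results known to us make further assumptions. Etingof and Varchenko \cite{EV} classify dynamical R-matrices of a prescribed shape which are of Hecke type or quasiclassical. Polishchuk \cite{P} classifies elliptic solutions of the associative Yang-Baxter equation. To our knowledge, the solutions of Belavin's original problem have not been classified for $n\geq 3$.

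In this paper we classify them for all $n$. \textit{Up to a scalar factor, every primitive solution is a tensor product of Belavin R-matrices of pairwise coprime sizes} (Theorem \ref{T:main}). In particular, if $n$ is a prime power then Belavin's R-matrices are the only ones. Primitivity is a weak form of the nondegeneracy condition of \cite{BD}, and it is needed to exclude, for instance, diagonal matrices. We assume nothing about the elliptic curve, the number or order of the poles, the value at $u=0$, or the existence of a classical limit. Thus the theorem is a quantum counterpart of the elliptic case of \cite{BD}, for R-matrices whose periodicity matrices act irreducibly.

We also prove a version in which no periodicity is assumed (Theorem \ref{T:sym}). Suppose that a $\Z_n\times\Z_n$-symmetric solution equals the flip at $u=0$ and has an invertible partial transpose. Then it is a tensor product of Belavin R-matrices and of one more factor, whose singular points lie in finitely many arithmetic progressions.

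The proof is elementary and self-contained. A symmetric R-matrix is encoded by one scalar function on $\C\times(\Z/n)^2$. We show that the Yang-Baxter equation is equivalent to a periodicity condition along each cyclic subgroup of $(\Z/n)^2$. When $n$ is a prime power, this forces the set of weights which vanish at a given $u$ either to have at most one point or to contain two nonparallel lines. The same is true of its complement. Since nonparallel lines in a plane meet, the zeros and poles are isolated points, and this determines the function. The idea of writing a Yang-Baxter relation with cyclic symmetry in terms of finite Fourier sums is an old one; see the account of the chiral Potts model in \cite{Pe}.

Two problems are not solved here. We do not list the nonelliptic factors in Theorem \ref{T:sym}. Nor do we classify elliptic R-matrices without the $\Z_n\times\Z_n$ symmetry, such as those obtained by fusion, or solutions on superspaces, where new examples have recently appeared \cite{X}.

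\section{R-matrices with $\Z_n\times\Z_n$ symmetry}

\paragraph{Preliminaries.} Let $n\geq 2$, $V=\C^n$, and let $A=(\Z/n)^2$, with standard basis $\epsilon_1,\epsilon_2$. Fix a primitive $n$-th root of unity $\zeta$ and operators $g_1,g_2$ on $V$ with $g_1^n=g_2^n=1$ and $g_1g_2=\zeta g_2g_1$. The operators $I_a=g_1^{a_1}g_2^{a_2}$, $a\in A$, form a basis of $\End\,V$, and
$$I_aI_b=\pr{a}{b}I_bI_a,\qquad \pr{a}{b}=\zeta^{a_1b_2-a_2b_1}.$$
This pairing is nondegenerate and $\pr{a}{a}=1$. Set $X_a=I_a\otimes I_a^{-1}$, and let $P$ be the flip of $V\otimes V$. The $X_a$ form a basis of the commutant of $g_1\otimes g_1$ and $g_2\otimes g_2$, and
\begin{equation}\label{E:X}
X_aX_b=\pr{a}{b}X_{a+b},\qquad P=\frac1n\sum_{a\in A}X_a.
\end{equation}

By an \textit{R-matrix} we mean a meromorphic function $R:\C\to\End(V\otimes V)$, invertible for generic $u$, such that
$$R^{12}(u)R^{13}(u+v)R^{23}(v)=R^{23}(v)R^{13}(u+v)R^{12}(u).$$
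In terms of $\cR=PR$ this equation reads
\begin{equation}\label{E:braid}
\cR^{12}(u)\cR^{23}(u+v)\cR^{12}(v)=\cR^{23}(v)\cR^{12}(u+v)\cR^{23}(u).
\end{equation}
We write $R\sim R'$ if $R'(u)=s(u)R(u)$ for a nonzero scalar meromorphic function $s$.

An R-matrix is \textit{regular} if, after multiplication by such a function, it is holomorphic at $0$ with $R(0)=P$. In this case (\ref{E:braid}) with $v=-u$ shows that $\cR(u)\cR(-u)\sim 1$. An R-matrix is \textit{dualizable} if its transpose $R^{t_1}(u)$ in the first factor is invertible for generic $u$.

\paragraph{Definition.} An R-matrix is \textit{symmetric} if it commutes with $g_1\otimes g_1$ and $g_2\otimes g_2$, that is, if $R(u)=\sum_a w_a(u)X_a$. A symmetric R-matrix is \textit{quasiperiodic} if
\begin{equation}\label{E:qp}
R(u+\omega_j)\sim (g_j\otimes 1)R(u)(g_j\otimes 1)^{-1},\qquad j=1,2,
\end{equation}
for some $\omega_1,\omega_2\in\C$ which are linearly independent over $\mathbb{R}$. It is \textit{primitive} if the set $\{a: w_a\not\equiv 0\}$ is not contained in a coset of a proper subgroup of $A$.

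\paragraph{}If $R(u)$ is nondegenerate as a tensor in $\End\,V\otimes\End\,V$, which is the condition used in \cite{BD}, then all $w_a$ are nonzero and $R$ is primitive. This is the case for all regular symmetric R-matrices.

\paragraph{The functions $f$ and $f^\vee$.} Let $G=\C\times A$. This is a one-dimensional complex Lie group containing $A$. A symmetric R-matrix defines two meromorphic functions $f,f^\vee$ on $G$ by
$$\cR(u)=\sum_{a}f(u,a)X_a,\qquad \cR(-u)^{-1}=\sum_a f^\vee(u,a)X_a.$$
By (\ref{E:X}),
\begin{equation}\label{E:fw}
f(u,m)=\frac1n\sum_a w_a(u)\pr{m}{a}.
\end{equation}

The partial transpose of a tensor $\sum B_i\otimes C_i$ is invertible exactly when the map $Y\mapsto\sum C_iYB_i$ of $\End\,V$ is invertible. For the tensor $PX_a$ this map is $Y\mapsto \mathrm{tr}(I_a^{-1}Y)I_a$. Hence $R$ is dualizable if and only if $f$ does not vanish identically on any component of $G$.

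When they are defined, we denote by $\nu,\nu^\vee:G\to\Z$ the orders of vanishing of $f$ and $f^\vee$. A function on $G$ is called invariant under an element or a subgroup of $G$ if it is invariant under the corresponding translations. Multiplying $R$ by a scalar function changes $\nu$ and $\nu^\vee$ by $A$-invariant functions.

\paragraph{Definition.} A symmetric R-matrix is \textit{admissible} if $f$ and $f^\vee$ do not vanish identically on any component of $G$, and neither $\nu$ nor $\nu^\vee$ is invariant under a nonzero element of $A$.

\begin{lem}\label{L:adm}
i) A regular dualizable symmetric R-matrix is admissible, and $\nu(0)<\nu(a)$ for all nonzero $a\in A$.

ii) A primitive quasiperiodic R-matrix is admissible. The function $f(y+z)/f(y)$ of $y\in G$ is $A$-invariant for every $z$ in the subgroup $H_0\subset G$ generated by $(\omega_1,-\epsilon_1)$ and $(\omega_2,-\epsilon_2)$.
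\end{lem}
\noindent
\textit{Proof.} i) Normalize $R$ so that $\cR(0)=1=X_0$. The inequality is then clear. It shows that $\nu$ is not invariant under any $a\neq 0$. Since $\cR(-u)^{-1}\sim\cR(u)$, the same conclusions hold for $f^\vee$.

ii) We have
$$(1\otimes I_b)X_a(I_b^{-1}\otimes 1)=X_{a-b}=(I_b^{-1}\otimes 1)X_a(1\otimes I_b).$$
Therefore (\ref{E:qp}) is equivalent to
\begin{equation}\label{E:qpf}
f(u+\omega_j,a)=s_j(u)f(u,a+\epsilon_j)
\end{equation}
with $s_j$ independent of $a$, and it implies a relation of the same form for $f^\vee$. This gives the nonvanishing of $f$ and $f^\vee$ on all components, as well as the last assertion.

Suppose that $\nu$ is invariant under a nonzero $e\in A$. Then $f(y+e)/f(y)$ is a function without zeros and poles on $G/H_0$, which is compact and connected. So it is a constant $\lambda$. By (\ref{E:fw}), $w_a=0$ unless $\pr{e}{a}=\lambda$, which contradicts primitivity.

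If $\nu^\vee$ is invariant under $e$, the same argument shows that $R^{-1}$ is a combination of the $X_a$ with $a$ in a coset $b+B$ of a proper subgroup $B$. Since the $X_a$, $a\in B$, span a subalgebra, $R$ is then a combination of the $X_a$ with $a\in -b+B$. This is again a contradiction. \qed

\paragraph{Belavin's R-matrix.} Let $L\subset\C$ be a lattice and $\sigma$ its Weierstrass function, so that
$$\sigma(u+\lambda)=\pm e^{\eta(\lambda)(u+\lambda/2)}\sigma(u),\qquad\lambda\in L.$$
Extend $\eta$ additively to $\frac1nL$. Choose an isomorphism $\iota:A\to\frac1nL/L$ and a number $\kappa\in\C\setminus L$. Set
\begin{equation}\label{E:bel}
\beta(u,a)=e^{\kappa\eta(\bar a)}\,\frac{\sigma(u+\bar a-\kappa)}{\sigma(u+\bar a)},
\end{equation}
where $\bar a\in\frac1nL$ represents $\iota(a)$. This does not depend on the choice of $\bar a$. Translation by an element of the kernel of
$$\pi:G\to\C/L,\qquad \pi(u,a)=u+\bar a,$$
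multiplies $\beta$ by a constant. The \textit{Belavin R-matrix} with data $(L,\iota,\kappa)$ is defined by $\cR(u)=\sum_a\beta(u,a)X_a$. We check in Proposition \ref{P:bel} that it is indeed an R-matrix.

If $\kappa$ is replaced by $\kappa+\lambda$ with $\lambda\in L$, then $\beta(u,a)$ is multiplied by a function of $u$ and by
\begin{equation}\label{E:char}
e^{\lambda\eta(\bar a)-\eta(\lambda)\bar a}.
\end{equation}
By Legendre's relation, these expressions are characters of $A$, and every character of $A$ occurs.

\paragraph{Remark.} One usually writes down $R$ rather than $\cR$. By (\ref{E:fw}), the weights $w_a$ have simple poles on $\frac1nL$ and constant multipliers along this lattice. Hence each is an exponential times a ratio of two theta functions, as in \cite{Be}. That $R$ and $PR$ are given by formulas of the same shape is well known; see \cite{LOZ}.

\paragraph{Tensor products.} Let $n=n_1\cdots n_r$ with pairwise coprime factors, and let $A^{(i)}\simeq(\Z/n_i)^2$ be the $n_i$-torsion subgroup of $A$. Then $A$ is the orthogonal direct sum of the $A^{(i)}$. Accordingly $V=V_1\otimes\dots\otimes V_r$ with $\dim V_i=n_i$, and $X_a=\bigotimes_i X_{a^{(i)}}$, where the $a^{(i)}$ are the components of $a$. If $R_i$ are symmetric R-matrices on $V_i$ with functions $f_i$, then $R_1\otimes\dots\otimes R_r$ is a symmetric R-matrix on $V$, with
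$$f(u,a)=\prod_i f_i(u,a^{(i)}).$$

\paragraph{Examples.} i) For $n=2$, formula (\ref{E:bel}) gives Baxter's eight-vertex R-matrix.

ii) Any function $R(u)=\sum_k w_k(u)\,g_1^k\otimes g_1^{-k}$ is diagonal in a fixed product basis, so it solves the Yang-Baxter equation. It satisfies (\ref{E:qp}) whenever $w_k(u+\omega_1)=w_k(u)$ and $w_k(u+\omega_2)=\zeta^{-k}w_k(u)$. These solutions form an infinite dimensional family, and they are not primitive.

\section{The Yang-Baxter equation as a periodicity condition}

\paragraph{3.1. Fourier components.} For a meromorphic function $\varphi$ on $G$ and $d\in A$, set
$$[\varphi]_d(y)=\sum_{c\in A}\varphi(y+c)\pr{c}{d},\qquad \Spec\,\varphi=\{d\in A:[\varphi]_d\not\equiv 0\}.$$
We have $\varphi=n^{-2}\sum_d[\varphi]_d$ and
\begin{equation}\label{E:cov}
[\varphi]_d(y+e)=\pr{e}{d}^{-1}[\varphi]_d(y),\qquad e\in A.
\end{equation}
Thus $\varphi$ is invariant under $e$ if and only if $\pr{e}{d}=1$ for all $d\in\Spec\,\varphi$.

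For $z\in G$ define
$$\varphi^+_z(y)=f(z-y)f(y),\qquad \varphi^-_z(y)=\frac{f^\vee(y-z)}{f(y)},\qquad \Psi^\pm_d(z,y)=[\varphi^\pm_z]_d(y).$$
The functions with the minus sign are considered only when $R$ is dualizable. Note that $\varphi_z^\pm$ is defined for every $z$, including the zeros and poles of $f$.

\begin{prop}\label{P:per}
i) The function $\cR(u)=\sum_a f(u,a)X_a$ satisfies (\ref{E:braid}) if and only if for all $d\in A$
\begin{equation}\label{E:plus}
f(z+d)\,\Psi^+_d(z,y)=f(z)\,\Psi^+_d(z+d,y).
\end{equation}
ii) For a dualizable symmetric R-matrix we also have, for all $d\in A$,
\begin{equation}\label{E:minus}
f(z)\,\Psi^-_d(z,y)=f(z+d)\,\Psi^-_d(z+d,y).
\end{equation}
\end{prop}
\noindent
\textit{Proof.} By (\ref{E:cov}) it is enough to consider $y=(v,0)$. Write $z=(u+v,m)$ and $b=m+d$.

i) The operators $X_m^{12}X_b^{23}$ are linearly independent, and $X_b^{23}X_c^{12}=\pr{c}{b}X_c^{12}X_b^{23}$. Together with (\ref{E:X}), this gives
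$$X^{12}_{m-c}X^{23}_bX^{12}_c=\pr{c}{b-m}X^{12}_mX^{23}_b=X^{23}_cX^{12}_mX^{23}_{b-c}.$$
Comparing the coefficients of $X^{12}_mX^{23}_b$, we see that (\ref{E:braid}) is equivalent to
\begin{equation}\label{E:coef}
\begin{split}
f(u+v,b)&\sum_c f(u,m-c)f(v,c)\pr{c}{b-m}\\
&=f(u+v,m)\sum_c f(u,b-c)f(v,c)\pr{c}{b-m}
\end{split}
\end{equation}
for all $m,b\in A$. This is (\ref{E:plus}).

ii) Introduce the following matrices, with rows and columns indexed by $A$:
$$M_{m,c}=f(u,m-c)\pr{m}{c},\qquad M'_{c,b}=f(u,b-c)\pr{c}{b},\qquad F_{m,c}=\pr{m}{c}.$$
Let $D(v)$ be the diagonal matrix with entries $f(v,c)$. Then (\ref{E:coef}) says that
$$M\,D(v)\,F\,D(u+v)=D(u+v)\,F\,D(v)\,M'.$$
By (\ref{E:X}), $\cR(u)X_c=\sum_m M_{m,c}X_m$ and $X_c\cR(u)=\sum_b M'_{c,b}X_b$. Hence the inverses of $M$ and $M'$ are obtained by replacing $\cR(u)$ with $\cR(u)^{-1}$:
$$(M^{-1})_{c,b}=f^\vee(-u,c-b)\pr{c}{b},\qquad (M'^{-1})_{m,c}=f^\vee(-u,c-m)\pr{m}{c}.$$
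Also $F^{-1}=n^{-2}F$. Inverting the matrix identity, we get
$$D(u+v)^{-1}F\,D(v)^{-1}M^{-1}=M'^{-1}D(v)^{-1}F\,D(u+v)^{-1}.$$
The $(m,b)$ entry of the left side is $\Psi^-_d(z+d,y)/f(z)$. That of the right side is $\Psi^-_d(z,y)/f(z+d)$. \qed

\paragraph{3.2. Existence.} The next statement is known (\cite{CC}, \cite{Ch}, \cite{Bo}, \cite{T}). We include the short proof that comes from Proposition \ref{P:per}.

\begin{prop}\label{P:bel}
Formula (\ref{E:bel}) defines a regular dualizable symmetric R-matrix.
\end{prop}
\noindent
\textit{Proof.} No $\beta(u,a)$ vanishes identically, and only $\beta(u,0)$ has a pole at $u=0$. So it remains to check (\ref{E:plus}) for $f=\beta$, $d\neq 0$ and generic $z$.

The function $\beta(z-y)\beta(y)/\beta(z)$ of $y$ descends to $\C/L$. It has simple poles at $0$ and $\pi(z)$, with residues $\rho$ and $-\rho$, where $\rho=\sigma(-\kappa)$. Hence $\Psi_d^+(z,y)/\beta(z)$ is an elliptic function with simple poles at $\pi(-c)$ and $\pi(z-c)$, $c\in A$, and with residues $\rho\pr{c}{d}$ and $-\rho\pr{c}{d}$. Since $\pr{d}{d}=1$, these data do not change when $z$ is replaced by $z+d$. So
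$$\frac{\Psi_d^+(z,y)}{\beta(z)}-\frac{\Psi_d^+(z+d,y)}{\beta(z+d)}$$
is constant in $y$. By (\ref{E:cov}) the constant is zero. \qed

\section{Zeros and poles of a symmetric R-matrix}

\paragraph{}Throughout this section $R$ is an admissible R-matrix. No periodicity is assumed.

\paragraph{4.1. Two lemmas.} The first lemma bounds the spectrum of $\varphi_z^\pm$ from above, and the second bounds it from below.

\begin{lem}\label{L:mon}
Let $z\in G$, $d\in A$, and let $d'$ be a multiple of $d$. If $d\in\Spec\,\varphi^+_z$ then $\nu(z+d')\geq\nu(z)$. If $d\in\Spec\,\varphi^-_z$ then $\nu(z+d')\leq\nu(z)$.
\end{lem}
\noindent
\textit{Proof.} For generic $y$, the function $\psi=\Psi^\pm_d(\,\cdot\,,y)$ is holomorphic at all points of $z+A$. By Proposition \ref{P:per}, $\psi f^{\mp1}$ is invariant under $d$, hence under $d'$. So, unless $\psi$ vanishes identically near $z$,
\begin{equation}\label{E:ord}
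\ord_{z+d'}\psi-\ord_z\psi=\pm\big(\nu(z+d')-\nu(z)\big).
\end{equation}
If $d\in\Spec\,\varphi_z^\pm$, we can choose $y$ so that $\psi(z)\neq0$. The left side is then nonnegative. \qed

\begin{lem}\label{L:two}
Let $z\in G$, $t\in A$, and let $e$ be a nonzero multiple of $t$. Then $\varphi^+_z$ and $\varphi^+_{z+t}$ are not both invariant under $e$. The same holds for $\varphi^-_z$ and $\varphi^-_{z+t}$.
\end{lem}
\noindent
\textit{Proof.} Suppose that $\varphi_z^+$ and $\varphi_{z+t}^+$ are invariant under $e$. Taking their quotient, we see that $\nu(x+t)-\nu(x)$ is invariant under $e$. Equivalently, $\nu(x+e)-\nu(x)$ is invariant under $t$, and hence under $e$. The sum of this function over any coset of $\Z e$ is zero, so the function is zero. This contradicts admissibility. For the minus sign, use $\nu^\vee$ in place of $\nu$. \qed

\paragraph{4.2. The divisor on a coset of a Sylow subgroup.} Let $p$ be a prime dividing $n$, and let $A_p\simeq(\Z/p^k)^2$ be the Sylow $p$-subgroup of $A$. We write $d_p$ for the component of $d\in A$ in $A_p$. It is a multiple of $d$.

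A \textit{line} with direction $d$ is a subset $z+\Z d$ of $G$, where $d\in A_p\setminus pA_p$. Two directions $d,d'$ are \textit{independent} if their images in $A_p/pA_p$ are linearly independent, that is, if $\pr{p^{k-1}d}{d'}\neq 1$. Independent directions generate $A_p$. Hence two lines with independent directions which lie in the same coset of $A_p$ have a common point.

The following proposition is the main step of the classification.

\begin{prop}\label{P:shape}
Let $O$ be a coset of $A_p$ in $G$, and let $h\in\Z$. Then one of the sets
$$S^+=\{z\in O:\nu(z)>h\},\qquad S^-=\{z\in O:\nu(z)\leq h\}$$
has at most one element.
\end{prop}
\noindent
\textit{Proof.} Fix a sign, and suppose that $S^\pm$ contains two distinct points $z$ and $z+t$. Let $e$ be a multiple of $t$ of order $p$. By Lemma \ref{L:two}, for one of these two points, say $x$, there is $c\in\Spec\,\varphi^\pm_x$ with $\pr{e}{c}\neq1$. Put $d=c_p$. Then $\pr{e}{d}\neq 1$, so $d\notin pA_p$. By Lemma \ref{L:mon}, the line $x+\Z d$ is contained in $S^\pm$.

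Now repeat this argument for the points $x$ and $x+d$, taking $e=p^{k-1}d$. We obtain a second line in $S^\pm$, whose direction $d'$ satisfies $\pr{p^{k-1}d}{d'}\neq1$. Thus $S^\pm$ contains two lines with independent directions.

Suppose that both sets have at least two elements. The direction of a line in $S^-$ is independent of at least one of the two directions found in $S^+$. The corresponding lines meet, which is impossible since $S^+$ and $S^-$ are disjoint. \qed

\paragraph{}Since $|A_p|\geq4$, the proposition says that on each coset of $A_p$ the function $\nu$ takes one value at all points, except for at most one point where it is smaller and at most one point where it is larger. We call this value the typical value. We call an exceptional point a \textit{$p$-pole} in the first case and a \textit{$p$-zero} in the second.

Let $\delta_p(z)$ be $\nu(z)$ minus the typical value on $z+A_p$. Thus $\nu-\delta_p$ is $A_p$-invariant, and $\delta_p$ depends only on the class of $\nu$ modulo $A_p$-invariant functions.

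\paragraph{4.3. The group of periods at $p$.} Set
$$H_p=\{z\in G:\ f(y+z)/f(y)\ \text{is $A_p$-invariant}\}.$$
Equivalently, $H_p$ consists of the common periods of the functions $f(y+a)/f(y)$, $a\in A_p$. It is a subgroup of $G$, and $\delta_p$ is $H_p$-invariant.

\begin{prop}\label{P:cosets}
i) The $p$-poles form one coset of $H_p$, and $\delta_p=-1$ on it. The group $H_p$ is discrete, and $H_p\cap A_p=0$.

ii) If there is a $p$-zero, then the set of $p$-poles is $H_p$ itself. The $p$-zeros then form one coset of $H_p$, and $\delta_p=1$ on it.
\end{prop}
\noindent
\textit{Proof.} Let $x$ be a $p$-zero. By Lemma \ref{L:mon}, every $d\in\Spec\,\varphi_x^+$ has $d_p=0$. So $f(x-y)f(y)$ is $A_p$-invariant, which gives
\begin{equation}\label{E:refl}
\delta_p(x-y)=-\delta_p(y),\qquad y\in G.
\end{equation}
Taking $y=x$, we see that $0$ is a $p$-pole. Since $\delta_p\not\equiv0$ by admissibility, it follows that a $p$-pole exists in all cases.

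Let $z$ be a $p$-pole. By Lemma \ref{L:mon}, $\varphi_z^-$ is $A_p$-invariant, that is, $f^\vee(y)/f(y+z)$ is $A_p$-invariant. Comparing two $p$-poles, we find that their difference lies in $H_p$. As $\delta_p$ is $H_p$-invariant, the $p$-poles form one coset of $H_p$. This coset is discrete and meets each coset of $A_p$ at most once. Hence $H_p$ is discrete and $H_p\cap A_p=0$.

Suppose that $\delta_p(z)\leq-2$. If $d_p\neq0$, then $\nu(z+d_p)-\nu(z)\geq2$. By (\ref{E:ord}), the function $\Psi_d^-(\,\cdot\,,y)$ then vanishes at $z$ to order at least $2$, for generic $y$. Therefore the derivative $\partial_z\varphi_z^-$ is also $A_p$-invariant. Dividing it by $\varphi_z^-$, we see that the logarithmic derivative of $f^\vee$ is $A_p$-invariant. Its residues are the values of $\nu^\vee$, so this contradicts admissibility. This proves i).

Part ii) follows from i) and (\ref{E:refl}). \qed

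\paragraph{Definition.} The prime $p$ is \textit{elliptic} for $R$ if $G/H_p$ is compact.

\begin{lem}\label{L:ell}
If $p$ is elliptic, then there is a $p$-zero, and so $0$ is a $p$-pole. Moreover, the image of $A_p$ lies in the identity component of $G/H_p$.
\end{lem}
\noindent
\textit{Proof.} The group $G/H_p$ is a finite disjoint union of elliptic curves. For a nonzero $a\in A_p$, the function $f(y+a)/f(y)$ descends to it, and its order at $y$ is $\delta_p(y+a)-\delta_p(y)$. Recall that a nonconstant function on an elliptic curve has at least two zeros and two poles, counted with multiplicity. If there were no $p$-zeros, our function would have just one simple zero, which is impossible.

So there is a $p$-zero $x$, and by Proposition \ref{P:cosets} the divisor of our function is
$$[0]+[x-a]-[-a]-[x].$$
There is no cancellation, since $a$ and $x$ are nonzero in $G/H_p$. The function vanishes at $0$, so it is nonconstant on the identity component. Both poles must lie in this component, and in particular $a$ does. \qed

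\paragraph{4.4. Comparison of two primes.} For the rest of this section we assume that
\begin{equation}\label{E:zero}
0\ \text{is a $p$-pole for every prime $p$ dividing $n$}.
\end{equation}
Then $H_p=\{z:\delta_p(z)=-1\}$.

\begin{prop}\label{P:link}
Let $p\neq q$ be primes dividing $n$. Then either $\delta_p=\delta_q$, or $A_p\subset H_q$ and $A_q\subset H_p$.
\end{prop}
\noindent
\textit{Proof.} Let $O$ be a coset of $A_p+A_q$ in $G$. Choose an origin in $O$, and write the points of $O$ as $(a,b)\in A_p\times A_q$. The sets $a=\mathrm{const}$ will be called rows, and the sets $b=\mathrm{const}$ columns. For $O=A_p+A_q$ we take $0$ as the origin.

A subgroup of $A_p+A_q$ is the sum of its intersections with $A_p$ and $A_q$. Since $H_p\cap A_p=0$, a coset of $H_p$ meets at most one row of $O$. Hence $\delta_p$ vanishes outside of two rows of $O$. Likewise $\delta_q$ vanishes outside of two columns. Finally, $\delta_p-\delta_q=(\nu-\delta_q)-(\nu-\delta_p)$, so on $O$ we can write
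\begin{equation}\label{E:sum}
\delta_p(a,b)-\delta_q(a,b)=h_1(a)+h_2(b).
\end{equation}

\noindent\textit{Case 1: $A_p\subset H_q$ or $A_q\subset H_p$.} By symmetry, assume the first inclusion. Then $\delta_q(a,b)$ does not depend on $a$. By (\ref{E:sum}), any two rows of $\delta_p$ differ by a constant. One of the rows is zero, so $\delta_p$ is constant on every row. Thus $A_q\subset H_p$.

\noindent\textit{Case 2: neither inclusion holds.} We may assume that $p$ is odd, so that $|A_p|\geq9$. We first show that the proper subgroup $K=H_q\cap A_p$ of $A_p$ is zero. Take $O=A_p+A_q$, and a column $b=b^*$ on which $\delta_q$ vanishes. By (\ref{E:sum}),
$$\delta_q(a,0)=\delta_p(a,0)-\delta_p(a,b^*)+\mathrm{const}.$$
So $\delta_q(a,0)$ takes the same value for all but at most two values of $a$. On the other hand, it equals $-1$ exactly for $a\in K$. If $K\neq0$, then $K$ and its complement in $A_p$ both have at least three elements, a contradiction.

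Thus $H_q\cap(A_p+A_q)=0$, and on any $O$ the function $\delta_q$ is nonzero at no more than two points. There is therefore a row on which $\delta_p$ and $\delta_q$ both vanish. By (\ref{E:sum}), $h_2$ is constant, that is, $\delta_p-\delta_q$ is constant on each row.

On the row $A_q$ through $0$, both functions equal $-1$ at $0$, so they coincide on this row. Hence $H_p\cap A_q=H_q\cap A_q=0$. It follows that on any row of any $O$, the function $\delta_p$ takes each nonzero value at most once. But $\delta_q$ vanishes at two or more points of the row, since $|A_q|\geq4$. So the constant $\delta_p-\delta_q$ is zero on every row. \qed

\paragraph{}Call $p$ and $q$ equivalent if $\delta_p=\delta_q$. For an equivalence class $J$, let $\delta_J$ and $H_J$ be the common function and group of its members. Let $A_J=\bigoplus_{p\in J}A_p\simeq(\Z/n_J)^2$. By Propositions \ref{P:cosets} and \ref{P:link},
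\begin{equation}\label{E:classes}
H_J\cap A_J=0,\qquad A_{J'}\subset H_J\quad\text{for } J'\neq J.
\end{equation}
In particular, $\nu-\sum_J\delta_J$ is invariant under every $A_p$, and hence under $A$.

\section{The classification theorems}

\paragraph{5.1. Splitting off the Belavin factors.} We call $u\in\C$ a \textit{singular point} of a dualizable symmetric R-matrix if $\nu(u,a)$ depends on $a$. This means that $R^{t_1}(u)$ is not invertible when $R$ is normalized to be holomorphic and nonzero at $u$. By an arithmetic progression we mean a coset of a cyclic, possibly zero, subgroup of $\C$.

\begin{prop}\label{P:split}
Let $R$ be an admissible R-matrix satisfying (\ref{E:zero}). Then there is a factorization $n=n_0n_1\cdots n_r$ into pairwise coprime integers such that
$$R\sim R_0\otimes R_1\otimes\dots\otimes R_r.$$
Here $R_i$, $i\geq1$, is a Belavin R-matrix on $\C^{n_i}$, and $R_0$ is a dualizable symmetric R-matrix on $\C^{n_0}$ whose singular points lie in finitely many arithmetic progressions. The primes dividing $n_0$ are exactly the nonelliptic ones.
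\end{prop}
\noindent
\textit{Proof.} Let $J$ be a class of elliptic primes. By Lemma \ref{L:ell} and (\ref{E:classes}), the image of the whole group $A$ lies in the identity component of $G/H_J$. So the map $\C\to G/H_J$ is onto, and it identifies $G/H_J$ with $\C/L$ for a lattice $L$. By (\ref{E:classes}), the projection $G\to\C/L$ kills $A_{J'}$ for $J'\neq J$ and is injective on $A_J$. Comparing orders, we see that it induces an isomorphism $\iota:A_J\to\frac{1}{n_J}L/L$. Let $\kappa\in\C\setminus L$ represent the image of the coset $\{\delta_J=1\}$.

Let $\beta_J$ be the function (\ref{E:bel}) for the data $(L,\iota,\kappa)$, pulled back to $G$ by the projection $A\to A_J$. Its order of vanishing is $\delta_J$. Put $\gamma=f/\beta_J$. For $p\in J$ and $a\in A_p$, the function $\gamma(y+a)/\gamma(y)$ is $H_J$-invariant. It has no zeros or poles, because $\nu-\delta_J$ is $A_p$-invariant. So it is constant. Hence $\gamma$ transforms under $A_J$ by a character. By (\ref{E:char}) we can make this character trivial by changing the representative $\kappa$. Then $f/\beta_J$ is $A_J$-invariant.

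Do this for every elliptic class, and let $f_0$ be $f$ divided by the product of all the $\beta_J$. Since $\beta_{J'}$ is $A_J$-invariant for $J'\neq J$, the function $f_0$ is $A_J$-invariant for every elliptic $J$. So $f_0(u,a)$ depends only on $u$ and on the components of $a$ at the nonelliptic primes. This gives the tensor decomposition, with $R_0$ defined by $f_0$. The factor $R_0$ is an R-matrix, since $R$ and the Belavin factors are.

Finally, modulo $A$-invariant functions, the order of $f_0$ is the sum of the $\delta_J$ over the nonelliptic classes. Each of these is supported on at most two cosets of $H_J$. The projection of such an $H_J$ to $\C$ is discrete and is not a lattice, so it is cyclic. \qed

\paragraph{5.2. Quasiperiodic R-matrices.} We can now solve Belavin's problem.

\begin{theo}\label{T:main}
Let $R$ be a primitive quasiperiodic R-matrix on $\C^n$, with periods $\omega_1,\omega_2$. Then there is a factorization $n=n_1\cdots n_r$ into pairwise coprime integers $n_i\geq 2$ such that
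$$R\sim R_1\otimes\dots\otimes R_r,$$
where $R_i$ is a Belavin R-matrix on $\C^{n_i}$ whose data $(L_i,\iota_i,\kappa_i)$ satisfy
\begin{equation}\label{E:periods}
\omega_j+L_i=\iota_i\big(\epsilon_j^{(i)}\big),\qquad j=1,2.
\end{equation}
Conversely, every such product is a primitive quasiperiodic R-matrix with these periods.

In particular $R$ is regular. If $n$ is a prime power, then $R$ is a Belavin R-matrix up to a scalar factor.
\end{theo}
\noindent
\textit{Proof.} By Lemma \ref{L:adm} ii), $R$ is admissible and $H_0\subset H_p$ for all $p$. So every prime dividing $n$ is elliptic, and (\ref{E:zero}) holds by Lemma \ref{L:ell}. Proposition \ref{P:split} gives the decomposition, with $n_0=1$. Condition (\ref{E:periods}) is the inclusion $H_0\subset H_J$.

Conversely, a product of Belavin R-matrices is a regular R-matrix by Proposition \ref{P:bel}, and so it is primitive. Under (\ref{E:periods}), translation by $(\omega_j,-\epsilon_j)$ multiplies each factor of $f$ by a constant. This gives (\ref{E:qpf}). \qed

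\paragraph{}For regular R-matrices, the symmetry and the relation between the two periodicity matrices need not be assumed.

\begin{cor}\label{C:irr}
Let $R$ be a regular R-matrix on $V$. Suppose that (\ref{E:qp}) holds for two $\mathbb{R}$-independent periods and for some operators $g_1,g_2\in GL(V)$ which act irreducibly on $V$. Then, up to a scalar factor, $R$ is a tensor product of Belavin R-matrices of pairwise coprime sizes.
\end{cor}
\noindent
\textit{Proof.} Normalize $R$ so that $R(0)=P$. Note that if conjugation by a constant operator multiplies $R$ by a scalar function, then this function is a constant root of unity, as one sees by taking determinants.

Since $R(u)\sim R^{21}(-u)^{-1}$, condition (\ref{E:qp}) implies
$$R(u+\omega_j)\sim(1\otimes g_j)^{-1}R(u)(1\otimes g_j).$$
So conjugation by $g_j\otimes g_j$ multiplies $R$ by a constant. Setting $u=0$ shows that this constant is $1$.

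Let $k=(g_2g_1)^{-1}g_1g_2$. Computing $R(u+\omega_1+\omega_2)$ in two ways, we see that conjugation by $k\otimes1$ multiplies $R$ by a constant. At $u=0$ this says that $k\otimes k^{-1}$ is a scalar. So $k$ is a scalar $\zeta$, and $\zeta^n=\det k=1$.

If $m$ is the order of $\zeta$, then $g_1^m$ and $g_2^m$ are scalars by Schur's lemma. The algebra generated by $g_1,g_2$ thus has dimension at most $m^2$. It is all of $\End\,V$, so $m=n$. After rescaling $g_1$ and $g_2$, Theorem \ref{T:main} applies. \qed

\paragraph{5.3. R-matrices without a periodicity assumption.}

\begin{theo}\label{T:sym}
Let $R$ be a regular dualizable symmetric R-matrix on $\C^n$. Then
$$R\sim R_0\otimes R_1\otimes\dots\otimes R_r,$$
where the factors have pairwise coprime sizes, $R_1,\dots,R_r$ are Belavin R-matrices, and the singular points of $R_0$ lie in finitely many arithmetic progressions. If $R(u+\lambda)\sim R(u)$ for all $\lambda$ in some lattice, then the factor $R_0$ is absent.
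\end{theo}
\noindent
\textit{Proof.} By Lemma \ref{L:adm} i), $R$ is admissible and satisfies (\ref{E:zero}), so Proposition \ref{P:split} applies. If $R(u+\lambda)\sim R(u)$, then $(\lambda,0)\in H_p$ for all $p$. If this holds for a lattice of $\lambda$, all primes are elliptic and $n_0=1$. \qed

\paragraph{}
{\bf Remark 1.} Theorem \ref{T:main} shows that Belavin's problem has no sporadic primitive solutions. Condition (\ref{E:periods}) is preserved by real linear automorphisms of $\C$ and does not involve the $\kappa_i$. So every solution belongs to a family in which the modulus and the $\kappa_i$ vary freely. As $\kappa\to0$ the function (\ref{E:bel}) tends to $1$, so $R$ tends to a scalar. Thus every such family has a classical limit, although this was not assumed.

{\bf Remark 2.} It is essential that $A$ has rank two. For $k\geq2$, the rational R-matrix of $O(2^k)$ is invariant under the Heisenberg group of $(\Z/2)^{2k}$, and Proposition \ref{P:per} holds for it with the same proof. But lines in $(\Z/2)^{2k}$ need not meet, and Proposition \ref{P:shape} fails: at some singular points the order of $f$ separates the symmetric basis matrices $I_a\neq 1$ from the skewsymmetric ones.

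\end{document}
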